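\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title[Uniqueness of Boundary Blow-up Solutions]
{Uniqueness of Boundary Blow-up Solutions in Regular Domains for Every Monotone Nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\Delta u=f(u)$ has at most one boundary blow-up solution whenever $f$ is continuous and nondecreasing and the bounded domain is regular for the Dirichlet problem. Regular domains turn out to be exactly those in which there is one and only one such solution for every continuous nondecreasing $f$ satisfying the Keller--Osserman condition.
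\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open set, and let $f:\R\to\R$ be continuous and nondecreasing. We consider the problem
\begin{equation}\label{P}
\Delta u=f(u)\quad\text{in }\Omega,\qquad u(x)\to+\infty\quad\text{as } d(x):=\dist(x,\partial\Omega)\to0,
\end{equation}
whose solutions are known as boundary blow-up, or large, solutions. By Keller (1957) and Osserman (1957), \eqref{P} is solvable in a smooth domain precisely when $f$ is positive somewhere and
\begin{equation}\label{KO}
\int^\infty\frac{dt}{\sqrt{\Phi(t)}}<\infty,\qquad \Phi(t):=\int_0^tf(s)\,ds.
\end{equation}
Their construction works in every domain that is regular for the Dirichlet problem.

Uniqueness has required more. Bandle and Marcus (1992) obtained it in smooth domains from boundary asymptotics, under structural conditions on $f$. Marcus and V\'eron (1997, 2004) and L\'opez-G\'omez, Maire and V\'eron (2020) treated boundaries that are locally graphs, with $f$ a power, convex, or close to superadditive. For arbitrary nondecreasing $f$, Costin and Dupaigne (2010) proved uniqueness in a ball. Costin, Dupaigne and Goubet (2012) asked whether monotonicity suffices in every smooth domain. Kim (2026) records this question as open even for ellipsoids.

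In rougher domains, the known results concern special nonlinearities. For powers, Le Gall (1999) and Marcus and V\'eron (2007) gave capacitary sufficient conditions for uniqueness, and Labutin (2003) characterized existence. Dong, Kim and Safonov (2008) allowed operators with measurable coefficients. They proved uniqueness for $t_+^p$ under a uniform exterior ball condition, and for $e^{at}$ in convex domains.

Theorem~\ref{T1} below shows that the hypotheses of the classical existence theorem already imply uniqueness: it is enough that $f$ be nondecreasing and $\Omega$ be regular. Theorem~\ref{T2} shows that no larger class of domains gives unique solvability for all $f$ satisfying \eqref{KO}.

When $f$ is convex and $f(0)=0$, a positive solution is a supersolution of its own linearized equation. Our main tool, Lemma~\ref{key}, is a substitute for this fact that holds for every nondecreasing $f$. It is built from the torsion function of the subgraph of a supersolution. Its proof combines the $P$-function of Weinberger (1971) with an elliptic regularization like that of Evans and Spruck (1991). We use the lemma first to improve a rough comparison of sub- and supersolutions to an exact one, with the help of the extrapolation device of Marcus and V\'eron (1998). We use it again to show that if the rough comparison fails, then the boundary has an irregular point. That point is found by a point-to-point iteration suggested by the one in Dong, Kim and Safonov (2008).

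Section~\ref{S2} contains definitions and standard lemmas, and Section~\ref{S3} the statements of the main results. The proofs occupy Sections~\ref{S4}--\ref{S6}.

\section{Preliminaries}\label{S2}

Differential inequalities are understood in the sense of distributions. We write $K=\R^n\setminus\Omega$. Unless stated otherwise, $N$ and $c$ are positive constants depending only on $n$.

\begin{definition}
An open set is \emph{regular} if each of its finite boundary points is regular for the Dirichlet problem for the Laplacian.
\end{definition}

\begin{definition}
A \emph{level} is a number $2^k$, $k=1,2,\dots$. Let $f\in C^\infty(\R)$ be nondecreasing and vanish exactly on $(-\infty,1]$. Put
\[
L(t)=\sqrt{t/f(t)}\quad(t>1),\qquad \rho(t)=\sum_{j\ge0}L(2^jt)\quad(t\text{ a level}),\qquad\rho(\infty)=0.
\]
We call $f$ \emph{admissible} if $\rho(2)<\infty$.
\end{definition}

Replacing $f$ by $\lambda f$ multiplies $L$ and $\rho$ by $\lambda^{-1/2}$. For levels $t\ge4$, monotonicity gives
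\begin{equation}\label{Lpsi}
cL(2t)\le\int_t^{2t}\frac{ds}{\sqrt{2\Phi(s)}}\le NL(t/2),\qquad L\le\sqrt2L(t)\ \text{ on }[t,2t].
\end{equation}
In particular, $\rho(2)<\infty$ is equivalent to \eqref{KO}.

\begin{definition}
Let $f$ be admissible. An \emph{$f$-subsolution} in an open set $D$ is a continuous $U:D\to[0,\infty)$ with $\Delta U\ge f(U)$. An \emph{$f$-supersolution} is a continuous $u:D\to(0,\infty]$ with $\Delta u\le f(u)$ in $\{u<\infty\}$. We denote by $\cS(\lambda)$ the set of $\lambda f$-supersolutions in $\R^n$ that equal $\infty$ on $K$.
\end{definition}

We use Kato's inequality in the following form. If $w$ is continuous, $h$ is locally bounded, and $\Delta w\ge h$ in $\{w>0\}$, then $\Delta w_+\ge h\ind_{\{w>0\}}$. It yields the comparison principle for nondecreasing $f$, and shows that the minimum of two supersolutions is a supersolution. If $\Omega$ is bounded, comparison with the constant $1$ gives $u\ge1$ for all $u\in\cS(\lambda)$.

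\begin{lemma}\label{bar}
There is $N_0=N_0(n)\ge1$ with the following property. Let $f$ be admissible, $t$ a level, and $F$ a nonempty closed set. Then there is a continuous $b:\R^n\to[0,\infty]$, smooth off $F$, such that
\[
b=\infty\text{ on }F,\qquad \Delta b\le f(t+b)\text{ off }F,\qquad b=0\text{ where }\dist(\cdot,F)\ge N_0\rho(t).
\]
Consequently, an $f$-subsolution in a ball of radius greater than $N_0\rho(t)$ is at most $t$ at the center.
\end{lemma}

\begin{proof}
For each level $s\ge t$ choose a smooth $0\le\chi_s\le1$ that equals $1$ where $\dist(\cdot,F)\le N_0\rho(2s)$ and $0$ where $\dist(\cdot,F)\ge N_0\rho(s)$. If $N_0$ is large, we can arrange $|\Delta\chi_s|\le L(s)^{-2}$. Put $b=\sum_ss\chi_s$. In the shell where $\chi_s$ varies, $t+b\ge s$ and $\Delta b\le f(s)$. The last assertion follows by comparison with $t+b$.
\end{proof}

We call $b$ the \emph{barrier} for $(f,t,F)$.

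For $n\ge3$, let $\Gamma$ be the fundamental solution of $-\Delta$, let $\cp$ be the Newtonian capacity, and let $h_F$ be the capacitary potential of a compact set $F$. For closed $F$ put
\[
W_F(y;a,b)=\int_a^b\cp\big(F\cap\overline B_r(y)\big)\,r^{1-n}\,dr,\qquad W=W_K.
\]

\begin{lemma}\label{wie}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] A point $y\in\partial\Omega$ is regular if and only if $W(y;0,1)=\infty$.
\item[(ii)] If $H\ge0$ is superharmonic in $B_{2r}(y)$ and $H\ge1$ on $F\cap\overline B_r(y)$, then $H(y)\ge c\min\{1,W_F(y;0,r)\}$.
\item[(iii)] If $|y-y'|\le a$, then $W_F(y';a,b)\le2^{n-2}W_F(y;2a,2b)$.
\end{enumerate}
\end{lemma}

Here (i) is Wiener's criterion and (ii) is Maz'ya's estimate; see Chapter~6 of Heinonen, Kilpel\"ainen and Martio (1993). Part (iii) follows from the inclusion of balls.

\section{Main results}\label{S3}

\begin{theorem}\label{T1}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded regular open set, and let $f:\R\to\R$ be continuous and nondecreasing. Suppose that $U,u\in C(\Omega)$ satisfy
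\[
\Delta U\ge f(U),\qquad\Delta u\le f(u),\qquad u(x)\to\infty\ \text{ as }d(x)\to0.
\]
Then $U\le u$. In particular, \eqref{P} has at most one solution.
\end{theorem}

\begin{theorem}\label{T2}
A bounded open set $\Omega$ is regular if and only if \eqref{P} has exactly one solution for every continuous nondecreasing $f$ that is positive somewhere and satisfies \eqref{KO}.
\end{theorem}

One step of the proof needs no assumption on $\partial\Omega$, and we state it separately.

\begin{theorem}\label{T3}
Let $\Omega$ be any bounded open set, and let $f$ be admissible with $\liminf\rho(t)/L(t)<\infty$ as $t\to\infty$ through levels. Let $U$ be an $f$-subsolution in $\Omega$. Suppose there are $M,\lambda>0$ such that $U\le Mu$ for all $u\in\cS(\lambda)$. Then $U\le u$ for all $u\in\cS(1)$.
\end{theorem}

\begin{remark}
Regular sets include Lipschitz domains, domains with the uniform exterior ball condition of Dong, Kim and Safonov (2008), and all bounded simply connected planar domains. Regularity is only a qualitative condition. The capacity density of $K$ may tend to zero at a boundary point, so two-sided bounds for $u$ in terms of $d$ are not available.
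\end{remark}

\begin{remark}
Neither hypothesis of Theorem~\ref{T1} can be omitted. There are infinitely many large solutions for $f(t)=t^2(1+\cos t)$ in a ball (Dumont, Dupaigne, Goubet and R\u adulescu, 2007). The same is true for subcritical powers in a punctured ball (V\'eron's example; see Costin, Dupaigne and Goubet, 2012). For a fixed $f$, uniqueness may also hold in some irregular domains, and we do not characterize these. Our proofs concern the Laplacian and do not cover measurable coefficients.
\end{remark}

\section{Proof of Theorem \ref{T3}}\label{S4}

Put $\alpha=2/(n+1)$. Let $g$ be admissible, let $B$ be a ball of radius $R$, and let $v\in C^\infty(\overline B)$ satisfy
\begin{equation}\label{hyp}
v>0,\quad\Delta v\le g(v)\quad\text{in }B,\qquad v=0,\quad 0<|\nabla v|\le m\quad\text{on }\partial B.
\end{equation}
For $\e>0$, let $\tau(x,s)$ solve
\[
\mathcal L\tau:=\Delta_x\tau+\e^2\tau_{ss}=-1\quad\text{in }G:=\{(x,s):x\in B,\ |s|<v(x)\},\qquad\tau=0\text{ on }\partial G,
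\]
and extend $\tau$ by zero. For $\beta\in C^\infty(\R)$ vanishing on $(-\infty,1]$, put
\[
I_\beta(x)=\int_0^{v(x)}\tau(x,s)\beta(s)\,ds.
\]

\begin{lemma}\label{key}
We have $0\le\tau\le R^2$, and $\tau$ is nonincreasing in $s>0$. There is a function $A\ge0$ in $B$, independent of $\beta$, such that
\begin{equation}\label{Ka}
\Delta I_\beta=\beta(v)A-\int_0^v\beta\,ds+O(\e^2)\quad\text{uniformly in }B,
\end{equation}
and, for all sufficiently small $\e$,
\begin{equation}\label{Kb}
A\le(1-\alpha)v+I_{g'}+NRm\quad\text{on }\{v\ge1\}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\tau$ follows by comparison with the torsion function of $B$. For $a>0$, the reflection of $G\cap\{s>a\}$ in the plane $s=a$ lies in $G$, so the maximum principle gives $\tau_s\le0$ for $s>0$. By Hopf's lemma and the strong maximum principle, $p:=-\tau_s$ is positive on $\overline G\cap\{s>0\}$. Define
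\[
Q=\frac{|\nabla_x\tau|^2+\e^2p^2+\alpha\tau}{p},\qquad A(x)=Q(x,v(x)).
\]
Differentiating $\tau(x,v(x))=0$, we obtain on the graph $s=v(x)$
\[
\nabla_x\tau=p\nabla v,\qquad -2\nabla_xp\cdot\nabla v-p_s|\nabla v|^2=p\Delta v+1-\e^2p_s.
\]
Hence $A=p(|\nabla v|^2+\e^2)$, and on the graph
\begin{equation}\label{Qs}
Q_s=-2\nabla_xp\cdot\nabla v-p_s|\nabla v|^2+\e^2p_s-\alpha=p\Delta v+1-\alpha.
\end{equation}
Also $\Delta I_\beta=\beta(v)p|\nabla v|^2-\int_0^v(1+\e^2\tau_{ss})\beta\,ds$. Two integrations by parts give \eqref{Ka}.

In the variables $(x,s/\e)$, the operator $\mathcal L$ is the Laplacian of $\R^{n+1}$. Let $D$ be the gradient in these variables, and let $H=D^2\tau+\mathrm{Id}/(n+1)$. The numerator $S=|D\tau|^2+\alpha\tau$ of $Q$ satisfies $DS=2HD\tau$ and $\mathcal LS=2|H|^2$. Since $\mathcal Lp=0$,
\[
\mathcal LQ=\frac2p\Big|H-\frac{D\tau\otimes Dp}{p}\Big|^2+\frac{2\alpha\tau|Dp|^2}{p^3}\ge0.
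\]

Let $h(x,s)=\int_0^sg(s')p(x,s')\,ds'$. On the graph, $h=I_{g'}$. With constants $C$ independent of $\e\le1$,
\[
\mathcal Lh=2\e^2g'p-\e^2\int_0^sg''p\,ds'\le2\e^3p^2+C\e,\qquad \mathcal L(\e\tau^2)\ge2\e^3p^2-C\e.
\]
Therefore
\[
Y=Q-h-(1-\alpha)s+\e\tau^2+C\e|x|^2-\e s
\]
satisfies $\mathcal LY\ge0$ for $s>0$. By \eqref{Qs} and \eqref{hyp}, $Y_s<0$ on the graph. So for any $s_0>0$, the maximum of $Y$ over $\overline G\cap\{s\ge s_0\}$ is attained where $s=s_0$.

Fix $s_0\in(0,1)$ so small that $\{v>s_0\}$ is $C^3$-close to $B$ and $|\nabla v|<2m$ on its boundary. Put $y=(s-s_0)/\e$. As $\e\to0$, the part of $G$ where $|y|<2R$ converges smoothly, in the variables $(x,y)$, to a cylinder over $\{v>s_0\}$. Boundary estimates give $|D\tau|\le NR$ for $|y|\le R$. On the lateral boundary of this part, comparison with the torsion function of an interior tangent ball gives $cR\le|D\tau|\le3mp$. Since $p$ is positive and harmonic in $(x,y)$, it follows that $p\ge cR/m$ for $y=0$. Thus $Q\le NRm$ for $s=s_0$, and \eqref{Kb} follows.
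\end{proof}

In the next two lemmas, $g$ is admissible, $t$ is a level, $u$ is a $g$-supersolution in $\R^n$, and $R\ge\rho(t)$, with $\rho$ computed for $g$. All balls are concentric, $R_0=(1+N_0)R$, and $B=B_{4R_0}$.

\begin{lemma}\label{reg}
For every $j\ge t$ there is $u_j\in C^\infty(\overline B)$ satisfying \eqref{hyp} with $m=2t/R_0$, such that
\[
|u_j-\min(u,j)|\le1/j\ \text{ in }B_R,\qquad u_j\le t+1/j\ \text{ in }B\setminus B_{R_0}.
\]
\end{lemma}

\begin{proof}
Take the center to be $0$. Let $b$ be the barrier for $(g,t,\overline B_R)$, and let $q=2t(1-|x|^2/16R_0^2)$. Put $\Psi=t+b$ in $B_{2R_0}$ and $\Psi=\min(t,q)$ elsewhere. Then $w=\min(u,\Psi,j)$ is continuous, positive in $B$, equal to $q$ near $\partial B$, and satisfies $\Delta w\le g(w)$. Its radial mollifications $w_\e$ satisfy $\Delta w_\e\le g(w_\e)+o(1)$ in $B$, and near $\partial B$ the difference $q-w_\e$ is a small constant. Add this constant and $q/(4tj)$ to $w_\e$, and take $\e$ small.
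\end{proof}

\begin{lemma}\label{flow}
For $0<\theta\le1$ there is an $e^{-\theta}g$-supersolution $v\ge u$ in $B_R$ with
\[
\min(v,t)\le u+N\theta\,\big(t+g(t)R^2\big).
\]
\end{lemma}

\begin{proof}
Put $E=t+g(t)R^2$ and $\mu=-\Delta u_j+g(u_j)\ge0$, with $j$ large. For $0\le\theta\le1$ let $v_\theta$ solve
\[
-\Delta v_\theta+g_\theta(v_\theta)=\mu\ \text{ in }B,\qquad v_\theta=0\ \text{ on }\partial B,\qquad g_\theta:=e^{-\theta}g.
\]
Then $v_0=u_j$, and $v_\theta$ is smooth and nondecreasing in $\theta$. The difference $y=v_\theta-u_j\ge0$ satisfies
\begin{equation}\label{y}
\Delta y=g_\theta(u_j+y)-g(u_j)\ge e^{-1}g(y)-g(u_j).
\end{equation}
Outside $B_{R_0}$ we have $g(u_j)\le2g(t)$. Extend $y$ by zero outside $B$, and apply Lemma~\ref{bar} to the positive part of $y-g(t)(64R_0^2-|x|^2)/n$ in $B_{8R_0}\setminus\overline B_{R_0}$. This gives $y\le NE$ on $\partial B_{3R_0}$. Since $\Delta y\ge-2g(t)$ in $B\setminus B_{3R_0}$, a radial barrier gives $|\nabla y|\le NE/R$ on $\partial B$. Thus $v_\theta$ satisfies \eqref{hyp} for $g_\theta$, with $m=NE/R$.

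Apply Lemma~\ref{key} to $v_\theta$, and put $z=(1-\alpha)v_\theta+I_{g_\theta'}+NE$. By \eqref{Ka} and \eqref{Kb},
\[
-\Delta z+g_\theta'(v_\theta)z\ge\alpha g_\theta(v_\theta)-O(\e^2).
\]
The derivative $\dot v=\partial_\theta v_\theta$ vanishes on $\partial B$ and solves $-\Delta\dot v+g_\theta'(v_\theta)\dot v=g_\theta(v_\theta)$. Hence $\alpha\dot v\le z+O(\e^2)$. As $I_{g_\theta'}\le Ng(v_\theta)R^2$, we get $\dot v\le NE$ wherever $v_\theta\le t$. Therefore $\min(v_\theta,t)\le u_j+N\theta E$.

Finally let $j\to\infty$. By \eqref{y} and Lemma~\ref{bar}, the functions $y$, and hence their Laplacians, are locally uniformly bounded in $B_R\cap\{u<\infty\}$. A subsequence converges there locally uniformly to some $y_\infty\ge0$. Take $v=u+y_\infty$ on that set, and $v=\infty$ on the rest of $B_R$.
\end{proof}

The next lemma adapts the argument of Marcus and V\'eron (1998). The factor $\lambda<1$ takes the place of convexity.

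\begin{lemma}\label{gap}
Let $U$ be an $f$-subsolution in $\Omega$, and let $1\le M<1/\lambda$. If $U\le Mu$ for all $u\in\cS(\lambda)$, then $U\le u$ for all $u\in\cS(\lambda)$.
\end{lemma}

\begin{proof}
Take $M\ge1$ minimal, and put $\kappa=\lambda/(1-\lambda)$. For $u\in\cS(\lambda)$ let $\tilde u=u-\kappa(U-u)_+$. Then $\tilde u\ge(1-\lambda M)u$, and Kato's inequality gives $\Delta\tilde u\le\lambda f(u)\ind_{\{U\le u\}}\le\lambda f(\tilde u)$. Thus $\tilde u\in\cS(\lambda)$ and $U\le M\tilde u$. It follows that $U\le\frac{M+M\kappa}{1+M\kappa}\,u$. Minimality forces $M=1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}.}
Fix $\sigma>1$. It suffices to show that $U/\sigma\le u$ for all $u\in\cS(\sigma^{-2})$. Indeed, let $u\in\cS(1)$ and $u(x_0)<\infty$. Lemma~\ref{flow}, applied with $t>u(x_0)$ in a ball containing $\overline\Omega$, gives $v\in\cS(\sigma^{-2})$ with $v(x_0)\to u(x_0)$ as $\sigma\to1$.

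Replace $U$ by $U/\sigma$ and $f$ by $f/\sigma$, so that now $\Delta U\ge f(\sigma U)$. Put
\[
\lambda_*=\sup\{\lambda\le1:\ U\le u\text{ for all }u\in\cS(\lambda)\}.
\]
The classes $\cS(\lambda)$ increase with $\lambda$, so Lemma~\ref{gap} gives $\lambda_*>0$. We must show that $\lambda_*=1$. Suppose not, and fix $\eta>0$ with $(1+2\eta)\lambda_*<1$. Let $\lambda=e^{\theta/3}\lambda_*$, with $\theta>0$ small. We claim that $U\le(1+\eta)u$ for all $u\in\cS(\lambda)$. By Lemma~\ref{gap}, this contradicts the definition of $\lambda_*$.

Let $t$ belong to an unbounded set of levels on which $\rho/L$ is bounded, and put $t'=t/\sqrt\sigma$. If the claim fails for some $u$, then for large $t$
\[
m:=\max_{\{u\le t'\}}\big(U-(1+\eta)u\big)>0.
\]
Since $(U-(1+\eta)u)_+$ is subharmonic, the maximum is attained at a point $x$ with $u(x)=t'$. Put $R=N_0\rho(t)/\sqrt{\lambda_*(1-\lambda_*)}$. Lemma~\ref{flow} gives an $e^{-2\theta/3}\lambda_*f$-supersolution $v\ge u$ in $B_{2R}(x)$. For small $\theta$, the function $\hat v=e^{\theta/3}v$ satisfies
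\begin{equation}\label{vhat}
\hat v(x)\le t'+C\theta t,
\end{equation}
where $C$ is independent of $\theta$, $t$ and $u$.

Let $b$ be the barrier for $(\kappa f,t,\R^n\setminus B_{2R}(x))$, with $\kappa$ small. Then $v+t+b$, extended by $\infty$, belongs to $\cS(\lambda')$ for some $\lambda'<\lambda_*$. So $U\le v+t+b$. Hence $w=(U-\hat v-m)_+$ vanishes near $K\cap\overline B_R(x)$, and we extend it by zero. Where $w>0$ we have $\Delta w\ge(1-\lambda_*)f(\sigma U)$.

By the definition of $m$, $w\le\eta u$ on $\{u\le t'\}$. So at points where $y:=w-\eta t/\sigma$ is positive, we have $u>t/\sigma$ and $\sigma U\ge t+y$. At these points
\[
\Delta y\ge(1-\lambda_*)f(t+y).
\]
Comparison with the barrier for $((1-\lambda_*)f,t,\R^n\setminus B_R(x))$, which vanishes at $x$, gives $w(x)\le\eta t/\sigma$. But \eqref{vhat} gives $w(x)\ge\eta t/\sqrt\sigma-C\theta t$. This is impossible for small $\theta$, which proves the claim.\qed

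\section{A rough comparison in regular domains}\label{S5}

In this section $n\ge3$, $f$ is admissible, $\Omega$ is regular but not necessarily bounded, and $U$ is an $f$-subsolution in $\Omega$.

\begin{theorem}\label{rough}
There are $M,\lambda>0$, depending only on $n$, such that $U\le Mu$ for every $u\in\cS(\lambda)$ with $u\ge1$.
\end{theorem}

Call a level $t$ \emph{good} if $\rho(t)\le N_*L(t)$, where $N_*=N_*(n)\ge4$ is chosen in the next lemma. This notion is the same for $f$ and for $\lambda f$. The lemma says that across a run of levels that are not good, even a set of small capacity makes a supersolution large.

\begin{lemma}\label{band}
Let $t$ be a level, and let $T$ be a level or $\infty$. Suppose that no level in $[t,T)$ is good. Let $v$ be an $f$-supersolution in $\R^n$ that equals $\infty$ on a closed set $F$. If $r>0$,
\[
\rho(T)\le r\le N_*^{-5}\rho(t),\qquad\cp\big(F\cap\overline B_r(y)\big)\ge r^{n-1}/\rho(t),
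\]
then $v\ge t/2$ in $B_{c\rho(t)}(y)$.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $N_*$. Let $E$ be a finite union of closed balls, $0<\eta\le1$, and $s$ a level with $\cp E\le c\eta L(s)^{n-2}$. We first show that
\begin{equation}\label{step}
v\ge s\text{ on }\{h_E\ge\eta\}\quad\Longrightarrow\quad v\ge s/2\text{ on }\{h_E\ge3\eta/4\}.
\end{equation}
The set $O=\{h_E>\eta/4\}$ has measure at most $N(\cp E/\eta)^{n/(n-2)}$. So $f(s)\,\Gamma*\ind_O\le s/6$ if $c$ is small. The function $\min(v,s)+f(s)\,\Gamma*\ind_O$ is superharmonic in $O$. It is therefore at least $s(4h_E/\eta-1)/3$ where $\eta/4<h_E<\eta$, and \eqref{step} follows.

Let $b(s)$ be the largest radius of a closed ball, centered in $\overline B_r(y)$, on which $v\ge s$. Applying \eqref{step} to balls tangent to such a ball from inside, we get
\begin{equation}\label{grow}
b(s/2)\ge b(s)+c\min\{b(s),L(s)\}.
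\end{equation}

Put $m=\lfloor\log_2(\rho(t)/r)\rfloor$, and let $0<a\le r$. By subadditivity there is $z\in\overline B_r(y)$ with $\cp(F\cap\overline B_a(z))\ge c2^{-m}(a/r)^2a^{n-2}$. Cover $F\cap\overline B_a(z)$ by a set $E\subset B_{2a}(z)$ as above, on which $v$ is as large as we please. We have $h_E\ge ca^{2-n}\cp E$ on $\overline B_a(z)$. Go down through the levels, starting with $\eta=1$, and apply \eqref{step} at each level with $L\ge N_1a$ until $\{h_E\ge\eta\}$ contains $\overline B_a(z)$. This is allowed if $N_1=N_1(n)$ is large. We find that $b(s)\ge a$ as soon as $N(m+\log(r/a))$ levels above $s$ satisfy $L\ge N_1a$.

Let $\ell(s)=\min\{L(s)/N_1,r\}$. Among the levels with $2^{-i-1}r<\ell(s)\le2^{-i}r$, all but the highest $N(m+i)$ thus have $b(s)\ge\ell(s)/2$. Summing \eqref{grow}, we obtain
\begin{equation}\label{sum}
b(s/2)\ge c\sum_{s'\ge s}\ell(s')-Nmr.
\end{equation}

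For $1\le i\le3m/4$ put $P_i=2^{-i}\rho(t)$, so that $P_i\ge N_*r$. Let $J_i$ be the set of levels with $P_i<\rho(s)\le2P_i$. These levels lie in $[t,T)$. So $L\le2P_i/N_*$ on $J_i$ and $\sum_{J_i}L\ge P_i/2$. Hence
\begin{equation}\label{block}
\sum_{s\in J_i}\min\{a,L(s)\}\ge\min\{N_*a/4,\,P_i/2\}\qquad\text{for all }a>0.
\end{equation}
The blocks with $m/2<i\le3m/4$ contribute at least $cN_*mr$ to the sum in \eqref{sum}. If $N_*$ is large, then $b\ge r$ after these blocks. By \eqref{grow} and \eqref{block}, each remaining block $J_i$ raises $b$ to at least $\min\{16b,cP_i\}$. Thus $b(t/2)\ge c\rho(t)$. Since $r\le N_*^{-5}\rho(t)$, the lemma follows.
\end{proof}

The next lemma is a capacitary estimate for superlinear nonlinearities. The test function is of the kind used by Baras and Pierre (1984), and the treatment of its gradient follows the idea of Maz'ya's truncation of potentials.

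\begin{lemma}\label{cv}
Let $0<q\le1$. Let $V$ be continuous, with $V=1$ on $[0,1]$ and $V(s)s^{-q}$ nondecreasing on $[1,\infty)$. Let $0<\delta\le\delta_0(n,q)$, $R=\delta^{-2}$, and let $F\subset\overline B_{3R}$ be compact. Suppose there is a continuous $u:\R^n\to(0,\infty]$ with
\[
u=\infty\text{ on }F,\qquad u(0)\le\delta^8,\qquad\Delta u\le\delta^8V(u)u\ \text{ in }\{u<\infty\}.
\]
Then $0\in D:=\{y\in B_R\setminus F:h_F(y)<\delta\}$, and every bounded continuous $w\ge0$ with $\Delta w\ge V(w)w$ in $D$ satisfies $w(0)\le\delta^2$.
\end{lemma}

\begin{proof}
Here $N$ may depend on $q$. Fix $S\ge1+\sup w$, and put $u_*=\min(u,S)$. Let $P=2\delta^8V(u_*)+\chi$, where $\chi\ge0$ is smooth, compactly supported in $\{u>S\}$, and very large near $F$. Let $\mathcal G$ be the Green function of $-\Delta+P$ in $\R^n$ with pole $0$. We may assume $\mathcal G\le\Gamma/2$ on $F$. Since $(-\Delta+P)u_*\ge Pu_*/2$,
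\begin{equation}\label{bud}
\int P\mathcal Gu_*\le2\delta^8;\qquad\text{also}\quad\int P\mathcal G\le1,\quad\Gamma*(P\mathcal G)=\Gamma-\mathcal G.
\end{equation}
Define $\mu=(P\mathcal G/\Gamma)\ind_{B_{15R}}\le P$ and $\phi=\Gamma*\mu$. We claim that
\begin{equation}\label{phi}
\phi(0)\le N\delta^4,\qquad\phi\le N\text{ in }\R^n,\qquad\phi\ge c_1\text{ on }F,
\end{equation}
with $c_1=c_1(n)>0$. For the first bound, split the integral into $\{u\ge1\}$ and $\{u<1\}$. For the second, split $\phi(y)=\int\Gamma(y-\xi)\mu(\xi)\,d\xi$ at $|\xi|=2|y|$. Then \eqref{bud} gives $\phi(y)\le2^{n-2}(1+\phi(0))$. For the third, let $y\in F$. The region $|\xi|\ge15R$ contributes at most $\Gamma(y)/4$ to $\Gamma*(P\mathcal G)(y)$. Hence
\[
\tfrac14\Gamma(y)\le\int\Gamma(y-\xi)\Gamma(\xi)\mu(\xi)\,d\xi\le2^{n-2}\Gamma(y)\big(\phi(y)+\phi(0)\big).
\]
This proves \eqref{phi}. In particular, $\phi\ge c_1h_F$.

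Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Then $\eta=\zeta(\phi/c_1\delta)\,\zeta(|y|/R)$ has compact support in $D$ and equals $1$ near $0$. Testing with $\Gamma\eta^k$, where $k=4+2/q$, gives
\begin{equation}\label{test}
w(0)+\int V(w)w\,\eta^k\,\Gamma\le\int w\,\eta^{k-2}E\,\Gamma,
\end{equation}
where
\[
E=NR^{-2}+N\delta^{-2}\big(\mu+|\nabla\phi|^2+|y|^{-2}\ind_{\{\phi\ge c_1\delta/2\}}\big).
\]

For $s\in\{1,2,4,\dots\}$ with $s\le S$, put $\mu^s=\mu\ind_{\{u_*\ge s\}}$, $\phi^s=\Gamma*\mu^s$ and $\phi_s=\phi-\phi^s$. Since $0\le\phi_s\le N$ and $|\Delta\phi_s|\le2\delta^8V(s)$, interpolation gives $|\nabla\phi_s|^2\le N\delta^8V(s)$. As $\phi_s(0)\le N\delta^4$, we have $|y|^{-2}\le N\delta^6V(s)$ wherever $\phi_s\ge c_1\delta/4$. Therefore $E\le\kappa V(s)+E^s$, where $\kappa=N\delta^4\le1$ and
\[
E^s=N\delta^{-2}\big(\mu^s+|\nabla\phi^s|^2+|y|^{-2}\ind_{\{\phi^s\ge c_1\delta/4\}}\big).
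\]

We next check that $\int E^s\Gamma\le N\delta^{-3}\phi^s(0)$. The term with $\mu^s$ is immediate. The function $N\phi^s-(\phi^s)^2/2$ is nonnegative, and minus its Laplacian is at least $|\nabla\phi^s|^2$. So $\int|\nabla\phi^s|^2\Gamma\le N\phi^s(0)$. For the set $F'=\{\phi^s\ge c_1\delta/4\}$, the inequality $|F'\cap B_r|\le Nr^2\cp(F'\cap\overline B_r)$ and Lemma~\ref{wie}(ii) give
\[
\int_{F'}|y|^{-n}\,dy\le NW_{F'}(0;0,\infty)\le N\phi^s(0)/\delta.
\]

At each point of $D$, choose $s$ with $s\le\max(1,w\eta^{2/q})<2s$. Then $w\eta^{k-2}\le2s$, and
\[
\kappa V(s)\,w\eta^{k-2}\le V(w)w\eta^k+\kappa^2.
\]
Indeed, if $w\eta^{2/q}\ge1$, then $V(s)\le\eta^2V(w)$. Otherwise $V(s)=1$, and one considers $\eta^2\ge\kappa$ and $\eta^2<\kappa$ separately. By \eqref{bud}, $\sum_ss\phi^s(0)\le4\delta^8$. So \eqref{test} yields
\[
w(0)\le N\kappa^2R^2+N\delta^{-3}\sum_ss\phi^s(0)\le N\delta^4\le\delta^2.\qedhere
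\]
\end{proof}

A general $f$ is not superlinear in the sense of Lemma~\ref{cv}. We use Lemma~\ref{key} to pass to a nonlinearity that is.

\begin{lemma}\label{next}
Let $T\ge32$ be a good level, $0<\delta\le\delta_0(n)$, $0<\lambda\le\delta^{19}$, and $z\in\Omega$. Let $v$ be a $\lambda f$-supersolution in $\R^n$ with
\[
v\ge T/32,\qquad v(z)<T/8,\qquad v=\infty\ \text{ on }K\cap B_{\delta^{-4}\rho(T)}(z).
\]
If $U(z)>4\delta^{-8}T$, then there are $R\le N\delta^{-3}\rho(T)$ and $x'\in\Omega\cap B_R(z)$ such that
\[
U(x')>\delta^{-10}v(x'),\qquad W(x';0,R)\le N\delta.
\]
\end{lemma}

\begin{proof}
Put $\tilde f(s)=f(\delta^{-8}s)$ and $q=\alpha/4$. Let $\chi$ be smooth and nondecreasing, equal to $0$ for $s\le T/8$ and to $1$ for $s\ge T/2$. Define $\beta$, vanishing for $s\le T/8$, by
\begin{equation}\label{beta}
(1-q)s\beta(s)=\chi(s)\tilde f(s)+\int_0^s\beta.
\end{equation}
Differentiation shows that $\beta(s)s^{-q}$ is nondecreasing. Also $s\beta(s)\ge\tilde f(s)$ for $s\ge T/2$. By Gronwall's inequality, for each $N$ there is $N'$ with
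\begin{equation}\label{gron}
T\beta(s)\le N'\tilde f(s)\qquad\text{for }s\le NT.
\end{equation}
With a small $c_2=c_2(n)$ chosen below, put
\[
V(s)=c_2\delta^{10}\max\{\beta(s),\beta(T)\},\qquad R=\delta^{-2}V(T)^{-1/2}.
\]
Since $V(T)\ge c_2\delta^2L(\delta^{-8}T)^{-2}$, we have $R\le N\delta^{-3}\rho(T)$. Let
\[
F=K\cap\overline B_{3R}(z),\qquad D=\{y\in B_R(z)\setminus F:h_F(y)<\delta\}.
\]
By regularity, $h_F$ is continuous and equal to $1$ at the points of $K\cap B_{3R}(z)$. So $\overline D\subset\Omega$, and Lemma~\ref{wie}(ii) gives $W(x';0,R)\le N\delta$ for all $x'\in D$. We assume that $U\le\delta^{-10}v$ in $D$, and derive a contradiction.

Apply Lemma~\ref{reg} to $v$, with $g=\lambda f$, level $T$, center $z$ and radius $\lambda^{-1/2}\rho(T)$. For large $j$ we get a smooth $\bar v$ with $\bar v(z)<T/8$, and with $\bar v\ge T/64$ and $U\le2\delta^{-10}\bar v$ in $D$. Now apply Lemma~\ref{key} to $\bar v$. Since $T$ is good and $\tau$ is nonincreasing in $s$,
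\[
I_{g'}\le NT+\lambda\sum_{i\ge0}\tau(\cdot,2^iT)f(2^{i+1}T)\le NT+2\lambda I_\beta.
\]
For the last step we used $\int_{2^{i-1}T}^{2^iT}\beta\ge\frac12\tilde f(2^{i-1}T)\ge\frac12f(2^{i+1}T)$.

With a small $\kappa=\kappa(n)$, consider in $D$
\[
w=U-\delta^{-8}(\bar v+T)-\kappa I_\beta.
\]
On $\{w>0\}$ we have $\kappa I_\beta\le2\delta^{-10}\bar v$, so $2\lambda I_\beta\le q\bar v$ for small $\delta$. Then \eqref{Kb} gives $A\le(1-3q)\bar v+NT$ wherever $\beta(\bar v)\ne0$. By \eqref{Ka}, \eqref{beta} and \eqref{gron}, on $\{w>0\}$
\[
-\Delta I_\beta\ge(2q\bar v-NT)\beta(\bar v)-\tilde f(\bar v)-O(\e^2)\ge q\bar v\beta(\bar v)-N\tilde f(\bar v)-O(\e^2).
\]
On the same set, $f(U)\ge\tilde f(\bar v+T)$. Take $\kappa$, then $c_2$, then $\delta_0$, and finally $\e$ small. Using \eqref{gron} when $\bar v\le T$, we obtain
\[
\Delta w\ge\tfrac12\tilde f(\bar v+T)+\kappa q\bar v\beta(\bar v)\ge2\delta^{-10}V(\bar v)\bar v\qquad\text{on }\{w>0\}.
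\]
The function $w_1=\frac12\delta^{10}w_+$ is at most $\bar v$. Hence $\Delta w_1\ge V(w_1)w_1$ in $D$.

Next put $u=\delta^8v$. Then $u(z)\le\delta^8T$, $u\ge\delta^8T/32$, and
\[
\Delta u\le\delta^8\lambda\tilde f(u)\le32\lambda\max\{\beta(u),\beta(T)\}\,u\le\delta^8V(u)u.
\]
Measure values in units of $T$ and lengths in units of $V(T)^{-1/2}$. Lemma~\ref{cv} then gives $w_1(z)\le\delta^2T$. Since $I_\beta(z)=0$, this means $U(z)\le4\delta^{-8}T$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{rough}.}
Let $\delta_i=i^{-2}$ and $\lambda_i=\delta_i^{2n+20}$. A \emph{triple of order $i$} consists of a point $x\in\Omega$, a level $t$, and a $\lambda_if$-supersolution $v\ge1$ in $\R^n$ such that, with $r=\delta_i^{-4}\rho(t)$,
\[
v(x)\le\delta_it,\qquad U(x)\ge\tfrac14\delta_i^{-9}t,\qquad v=\infty\ \text{ on }F:=K\cap\overline B_{5r}(x).
\]
We claim that for $i\ge i_0(n)$, every triple of order $i$ produces a triple $(x',t',v')$ of order $i+1$, with radius $r'$, such that
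\begin{equation}\label{it}
t'\ge2t,\qquad r'\le(1-c)r,\qquad|x'-x|\le r-r',\qquad W(x';0,2r)\le N\delta_i.
\end{equation}

The claim implies the theorem with $M=\delta_{i_0}^{-10}$ and $\lambda=\lambda_{i_0}$. Indeed, if $U(x)>Mu(x)$, let $t$ be the least level with $u(x)\le\delta_{i_0}t$. Then $(x,t,u)$ is a triple of order $i_0$. Iteration gives points $x_i\to y$ with $|y-x_i|\le r_i\to0$ and $U(x_i)\to\infty$. So $y\in\partial\Omega$. By Lemma~\ref{wie}(iii),
\[
W(y;0,r_{i_0})=\sum_iW(y;r_{i+1},r_i)\le N\sum_i\delta_i<\infty,
\]
which contradicts the regularity of $y$.

To prove the claim, write $\delta=\delta_i$, $\lambda=\lambda_i$ and $\varrho=\lambda^{-1/2}\rho(t)$. Note that $r=\delta^{n+6}\varrho$.

\smallskip
\emph{Step 1: there is a good level $T\ge t$.} Suppose not, and let $y\in K\cap B_r(x)$. Since $v(x)<t/2$, Lemma~\ref{band} for $\lambda f$ gives $\cp(K\cap\overline B_s(y))<s^{n-1}/\varrho$ for all small $s$. This contradicts $W(y;0,1)=\infty$. Hence $B_r(x)\subset\Omega$, and Lemma~\ref{bar} gives $U(x)\le t$, which is false. From now on, $T$ is the least good level with $T\ge t$.

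\smallskip
\emph{Step 2: moving to this level.} Let $b$ be the barrier for $(f/2,t,\R^n\setminus B)$, where $B=B_{2N_0\rho(t)}(x)$. The positive part of $U-\frac18\delta^{-10}v-t-b$ is subharmonic in $B\cap\{v<\delta T\}$. It vanishes near $\partial B$ and is positive at $x$. So there is $z\in\Omega$ with
\begin{equation}\label{z}
|z-x|\le2N_0\rho(t),\qquad v(z)=\delta T,\qquad U(z)>\tfrac18\delta^{-9}T>4\delta^{-8}T.
\end{equation}

\smallskip
\emph{Step 3: the Wiener integral at $z$.} Put $a=\lambda^{-1/2}\rho(T)$. The function
\[
\min(v,T)+\lambda f(T)\big(4\delta^2a^2-|\cdot-z|^2\big)/2n
\]
is superharmonic. Since $T$ is good, its value at $z$ is at most $N\delta T$. Lemma~\ref{wie}(ii) gives $W_F(z;0,\delta a)\le N\delta$. If $\delta a\le s\le4r$, then $a\le s/\delta\le N_*^{-5}\varrho$. As $v(x)<t/2$, Lemma~\ref{band} for $\lambda f$ gives $\cp(F\cap\overline B_{s/\delta}(z))<(s/\delta)^{n-1}/\varrho$. These radii therefore contribute at most $4\delta^{1-n}r/\varrho\le\delta$. Thus
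\begin{equation}\label{Wz}
W(z;0,4r)\le N\delta.
\end{equation}

\smallskip
\emph{Step 4: the new supersolution.} Put $a'=\lambda_{i+1}^{-1/2}\rho(T)$ and $a''=(2+N_0)a'$. Let $b'$ be the barrier for $(\lambda_{i+1}f,T,\overline B_{a'}(z))$. Define $\Psi=T+b'$ in $B_{a''}(z)$, and $\Psi=T(a''/|\cdot-z|)^{n-2}$ elsewhere. This is a $\lambda_{i+1}f$-supersolution, and $\Psi\le T/32$ outside $B_{32a''}(z)$.

Apply Lemma~\ref{flow} to $v$ in $B_{33a''}(z)$, with level $T$ and $\theta=\log(\lambda_i/\lambda_{i+1})\le N/i$. Since $T$ is good, we obtain a $\lambda_{i+1}f$-supersolution $\hat v\ge v$ with $\hat v(z)\le\delta T+N\theta T\le T/32$. Put
\[
v'=\min(\hat v+T/32,\Psi)+T/32
\]
in this ball, and $v'=\Psi+T/32$ outside. Then $v'$ is a $\lambda_{i+1}f$-supersolution in $\R^n$ with $v'(z)<T/8$ and $v'=\infty$ on $F\cap B_{a'}(z)$. Also $v'\ge T/32\ge1$, because $T\ge t\ge1/\delta$.

\smallskip
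\emph{Step 5: the new point.} By \eqref{z}, Lemma~\ref{next} applies to $v'$ and gives $R$ and $x'$. Let $t'$ be the least level with $v'(x')\le\delta_{i+1}t'$. Then $t'\ge2T$ and
\[
U(x')>\tfrac12\delta_i^{-10}\delta_{i+1}t'\ge\tfrac14\delta_{i+1}^{-9}t'.
\]
Since $T$ is good, $\rho(t')\le(1-1/N_*)\rho(T)$. So $r'\le(1-c)r$ for large $i$, while $|x'-x|\le N\delta r\le r-r'$. It follows that $\overline B_{5r'}(x')\subset\overline B_{5r}(x)\cap B_{a'}(z)$. Hence $(x',t',v')$ is a triple of order $i+1$. Finally, Lemma~\ref{wie}(iii) and \eqref{Wz} give
\[
W(x';0,2r)\le W(x';0,R)+2^{n-2}W(z;0,4r)\le N\delta.
\]
This proves \eqref{it}.\qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S6}

Let $\Omega$ be bounded and regular, and let $\tau_\Omega\in C(\overline\Omega)$ solve $\Delta\tau_\Omega=-1$ with zero boundary values. If $n=2$, then $\tau_\Omega$ is a weak barrier for $\Omega\times\R$. So this cylinder is regular, and the results of Section~\ref{S5} apply after adding a dummy variable.

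The nonlinearities excluded from Theorem~\ref{T3} can be handled by radial barriers.

\begin{lemma}\label{slow}
Let $f$ be admissible, with $L(t)/\rho(t)\to0$ as $t\to\infty$ through levels. If $\lambda>1$, $U$ is a $\lambda f$-subsolution in $\Omega$, and $u\in\cS(1)$, then $U\le u$.
\end{lemma}

\begin{proof}
Let $\psi(s)=\int_s^\infty(2\Phi)^{-1/2}$ and $\varphi=\psi^{-1}$, so that $\varphi''=f(\varphi)$. We have $\rho(2t)/\rho(t)\to1$. By \eqref{Lpsi}, $\psi(s)$ is therefore comparable to $\rho(t)$ for $t/4\le s\le t/2$ and large levels $t$, and
\[
\omega(r):=\frac{|\varphi'(r)|}{r\varphi''(r)}\le\frac{\sqrt2\,L(\varphi(r))}{r}\to0\qquad\text{as }r\to0.
\]
No large level $t$ is good. By Wiener's criterion, each $y\in\partial\Omega$ satisfies the capacity condition of Lemma~\ref{band} for arbitrarily small $r$. Hence $u\ge t/2$ where $d<c\rho(t)$. In other words, there is $c_0>0$ such that $u\ge\varphi(\delta)$ where $d\le c_0\delta$, for all small $\delta$.

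Fix $\theta>1$ with $\theta^4<\lambda$, and let $y\in\partial\Omega$. In the annulus $c_0\delta<|x-y|<a$, put $r=\theta|x-y|+\delta$ and $v=\varphi(r)-\varphi(\theta a)$. If $a$ is small, independently of $y$ and $\delta$, then
\[
\Delta v\ge\varphi''(r)\big[\theta^2-(n-1)\theta(\theta+1/c_0)\,\omega(r)\big]\ge f(v).
\]
So $v\le u$ by comparison. Letting $\delta\to0$, we get $u\ge\varphi(\theta d)-\varphi(\theta a)$ where $d<a$.

Now let $x_0\in\Omega$, $R=d(x_0)$, $\kappa=1-1/\theta$, and $\xi=(|x-x_0|^2+\kappa^2R^2)^{1/2}$. In the ball $\{\xi<R\}$, whose closure lies in $\Omega$, put $r=\theta^2(R-\xi)$ and $w=\varphi(r)$. If $R$ is small, then
\[
\Delta w\le\theta^4\varphi''(r)\big[1+n\omega(r)/\kappa\big]\le\lambda f(w).
\]
So $U(x_0)\le w(x_0)=\varphi(\theta d(x_0))$.

Thus $U/\theta\le u$ near $\partial\Omega$. Since $U/\theta$ is an $f$-subsolution, this holds in all of $\Omega$. Let $\theta\to1$.
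\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
First let $f$ be admissible. Replace $U$ by $U_+$, and extend $u$ by $\infty$, so that $u\in\cS(1)$. If $\liminf\rho/L<\infty$, then Theorems~\ref{rough} and~\ref{T3} give $U\le u$. Otherwise, fix $x_0\in\Omega$. Lemma~\ref{flow} gives $v_\theta\in\cS(e^{-\theta})$ with $v_\theta(x_0)\to u(x_0)$ as $\theta\to0$. Lemma~\ref{slow}, applied to $e^{-\theta}f$, gives $U\le v_\theta$. So again $U\le u$.

Now let $f$ be continuous and nondecreasing. The function $u$ is bounded below. We may assume the same of $U$, by taking its maximum with a negative quadratic polynomial whose Laplacian is at least $f(0)$. If $f$ were bounded above, or if \eqref{KO} failed, there would be entire radial subsolutions with arbitrarily large value at a given point (Keller, 1957; Osserman, 1957). Comparison with $u$ excludes this.

Choose $1=a_0<a_1<\cdots$ with $f(a_k)=f(1)+k$. Take a smooth nondecreasing $f_1$ that vanishes exactly on $(-\infty,1]$ and satisfies $f_1(a_k)=k$. Then $f_1$ is admissible, and $|f-f_1|\le C$ on the ranges of $U$ and $u$. So $U-C\tau_\Omega$ and $u+C\tau_\Omega$ satisfy the hypotheses of the theorem with $f_1$ in place of $f$. By the first part, $U-u\le2C\tau_\Omega$. Thus the subharmonic function $(U-u)_+$ tends to zero at $\partial\Omega$, and $U\le u$.\qed

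\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}
If $\Omega$ is regular, the solutions with constant boundary values $m$ increase to a solution of \eqref{P} as $m\to\infty$, by the Keller--Osserman bound. It is unique by Theorem~\ref{T1}.

Conversely, let $0\in\partial\Omega$ be irregular. We construct an admissible $f$ for which \eqref{P} has no solution. After scaling, $\overline\Omega\subset B_1$. For $j\ge0$ let $K_j=K\cap\{2^{-j-1}\le|x|\le2^{-j}\}$, and write $h[\,\cdot\,]$ for capacitary potentials relative to $B_4$. Wiener's criterion gives $\sum_jh[K_j](0)<\infty$; see Section~7.7 of Armitage and Gardiner (2001). Choose neighborhoods $F_j\subset\{2^{-j-2}<|x|<2^{1-j}\}$ of $K_j$, each a finite union of closed balls, with $\sum_jh[F_j](0)<\infty$. Then choose levels $t_j\nearrow\infty$ so slowly that $t_j=o(j)$ and the superharmonic function $H=\sum_jt_jh[F_j]$ is finite at $0$.

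Let $D=\Omega\setminus\bigcup_jF_j$. Each set $D_j=\overline D\cap\{|x|\ge2^{-j-2}\}$ is a compact subset of $\Omega$. Choose an admissible $f$ growing so fast that $N_0\rho(t_j)<\dist(D_j,K)$ for all $j$. By Lemma~\ref{bar}, every solution $u$ of $\Delta u=f(u)$ in $\Omega$ satisfies $u\le t_j$ on $D_j$. Thus $u$ is subharmonic, $u\le H$ on $\partial D\setminus\{0\}$, and $u_+=o(\log(1/|x|))$ as $x\to0$ in $D$. By the maximum principle, $u\le H$ in $D$.

Since $\liminf_{x\to0}H(x)=H(0)<\infty$, there are points $x_k\to0$, $x_k\ne0$, along which $H$ is bounded. As $H\ge t_j$ on $F_j$, these points eventually lie in $D$. So $u(x_k)$ is bounded above, and $u$ does not solve \eqref{P}.\qed

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}}
\item Armitage, D. H., Gardiner, S. J. (2001). \emph{Classical Potential Theory}. Springer.
\item Bandle, C., Marcus, M. (1992). ``Large'' solutions of semilinear elliptic equations: existence, uniqueness and asymptotic behaviour. \emph{J. Anal. Math.} 58.
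\item Baras, P., Pierre, M. (1984). Singularit\'es \'eliminables pour des \'equations semi-lin\'eaires. \emph{Ann. Inst. Fourier} 34.
\item Costin, O., Dupaigne, L. (2010). Boundary blow-up solutions in the unit ball: asymptotics, uniqueness and symmetry. arXiv:1003.3578.
\item Costin, O., Dupaigne, L., Goubet, O. (2012). Uniqueness of large solutions. arXiv:1202.2217.
\item Dong, H., Kim, S., Safonov, M. (2008). On uniqueness of boundary blow-up solutions of a class of nonlinear elliptic equations. \emph{Comm. Partial Differential Equations} 33; arXiv:0705.2287.
\item Dumont, S., Dupaigne, L., Goubet, O., R\u adulescu, V. (2007). Back to the Keller--Osserman condition for boundary blow-up solutions. \emph{Adv. Nonlinear Stud.} 7.
\item Evans, L. C., Spruck, J. (1991). Motion of level sets by mean curvature I. \emph{J. Differential Geom.} 33.
\item Heinonen, J., Kilpel\"ainen, T., Martio, O. (1993). \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}. Oxford University Press.
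\item Keller, J. B. (1957). On solutions of $\Delta u=f(u)$. \emph{Comm. Pure Appl. Math.} 10.
\item Kim, S. (2026). Boundary blow-up solutions: gradient asymptotics and uniqueness. arXiv:2608.17186.
\item Labutin, D. (2003). Wiener regularity for large solutions of nonlinear equations. \emph{Ark. Mat.} 41.
\item Le Gall, J.-F. (1999). \emph{Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser.
\item L\'opez-G\'omez, J., Maire, L., V\'eron, L. (2020). General uniqueness results for large solutions. arXiv:1912.10861.
\item Marcus, M., V\'eron, L. (1997). Uniqueness and asymptotic behavior of solutions with boundary blow-up for a class of nonlinear elliptic equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14.
\item Marcus, M., V\'eron, L. (1998). The boundary trace of positive solutions of semilinear elliptic equations: the subcritical case. \emph{Arch. Rational Mech. Anal.} 144.
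\item Marcus, M., V\'eron, L. (2004). Existence and uniqueness results for large solutions of general nonlinear elliptic equations. \emph{J. Evol. Equ.} 3.
\item Marcus, M., V\'eron, L. (2007). Maximal solutions of the equation $\Delta u=u^q$ in arbitrary domains. \emph{C. R. Math. Acad. Sci. Paris} 344.
\item Osserman, R. (1957). On the inequality $\Delta u\ge f(u)$. \emph{Pacific J. Math.} 7.
\item Weinberger, H. F. (1971). Remark on the preceding paper of Serrin. \emph{Arch. Rational Mech. Anal.} 43.
\end{list}}

\end{document}
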